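\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\ACat}{\mathcal{A}}
\newcommand{\PCat}{\mathcal{P}}
\newcommand{\Harm}{\mathcal{H}}
\newcommand{\eu}{\mathsf{eu}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\title{Hard Lefschetz theorem for Cherednik algebras on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}
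\begin{document}
\begin{abstract}
Simple modules in the category $\OCat$ of a rational Cherednik algebra define sheaves on a projective space. We prove the hard Lefschetz theorem and the Hodge--Riemann relations for the Ext groups between these sheaves, for every finite linear group and every real parameter. We also obtain a Lefschetz theorem for Ext groups in $\OCat$ itself. No geometric realization of $\OCat$ is used: the proof combines weighted Hodge theory on a Koszul complex with an $\mathfrak{sl}_2$-orbit argument.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\h$ be a complex vector space of dimension $n>0$ and let $W\subset\operatorname{GL}(\h)$ be a finite group. Etingof and Ginzburg, \cite{EG}, attached to these data a family of algebras $H=H_c$, the rational Cherednik algebras. Their categories $\OCat$ were defined in \cite{GGOR}.

For the cyclotomic groups, a conjecture of Varagnolo and Vasserot, \cite{VV}, identifies $\OCat$ with a part of an affine parabolic category $\OCat$. It was proved by Losev, \cite{L}, in an asymptotic form, and by Rouquier, Shan, Varagnolo and Vasserot, \cite{RSVV}. Webster, \cite{We}, gave a diagrammatic model. These results determine the multiplicities in $\OCat$ and, together with \cite{SVV}, show that $\OCat$ is Koszul. All of this ultimately rests on the Hodge theory of auxiliary varieties. One would like to know whether Cherednik modules have a Hodge theory of their own.

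The natural place to test this is a compact space. Etingof, \cite{E1}, defined sheaves of Cherednik algebras on any smooth variety $X$ with a finite group action. If simple modules over these sheaves behave like pure Hodge modules, then for projective $X$ their Ext groups should satisfy the hard Lefschetz theorem and the Hodge--Riemann relations. In this paper we prove these statements for $X=\PP(\h)$ and the modules that come from $\OCat$.

\subsection{Main results}
Let $\ACat$ be the category of $H$-modules on which the Euler element is diagonalizable. Let $\PCat$ be its quotient by the Serre subcategory of modules on which $\h^*$ acts locally nilpotently. This is the description in homogeneous coordinates of modules over Etingof's twisted sheaves on $\PP(\h)$, see \cite{BM}. We take it as the definition.

Assume that $c$ is real, see Section \ref{SS_Cher}, and let $L,L'$ be simple objects of $\OCat$. Writing $\Delta(\tau)$ for the standard modules, set
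$$E(v)=\sum_{\tau\in\operatorname{Irr}W}\ \sum_{i,j}\dim\Ext^i_H(\Delta(\tau),L)\,\dim\Ext^j_H(\Delta(\tau),L')\,v^{i+j}.$$
In Section \ref{SS_Ext} we define explicit operators $\eta_\lambda=\eta_0+\lambda u$, $\lambda\in\mathbb{R}$, of degree $2$ on $\Ext^\bullet_{\PCat}(L,L')$. Here $u$ plays the role of the hyperplane class.

\begin{Thm}\label{Thm:main}
There is a decomposition $\Ext^m_{\PCat}(L,L')=\bigoplus_{p+q=m}\mathsf{H}^{p,q}$, with $p,q\in\Z$, for which $\eta_\lambda$ has type $(1,1)$ and the following holds.
\begin{enumerate}
\item $\displaystyle\sum_m\dim\Ext^m_{\PCat}(L,L')\,v^m=\frac{E(v)-v^{2n}E(v^{-1})}{1-v^2}$.
\item There are perfect sesquilinear pairings $Q:\mathsf{H}^{p,q}\times\mathsf{H}^{n-1-q,n-1-p}\rightarrow\C$.
\item For $\lambda\gg0$ and all $k\geqslant0$, the map
$$\eta_\lambda^k:\Ext^{n-1-k}_{\PCat}(L,L')\rightarrow\Ext^{n-1+k}_{\PCat}(L,L')$$
is an isomorphism.
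\item Let $\lambda\gg0$ and $k=n-1-p-q\geqslant0$. Then $(-1)^qQ(\eta_\lambda^ka,a)>0$ for every nonzero $a\in\mathsf{H}^{p,q}$ with $\eta_\lambda^{k+1}a=0$.
\end{enumerate}
\end{Thm}

The hyperplane class alone does not satisfy (3). For instance, let $\Z/2\Z$ act on $\C^2$ by a reflection, and let $L=L'$ be the product of a finite dimensional simple module in one variable with the polynomials in the other. Then $\Ext^0_{\PCat}$ and $\Ext^2_{\PCat}$ are one-dimensional, and $u$ acts by zero.

There is also an affine statement. Recall that $\Ext_H$ agrees with $\Ext_{\OCat}$ on $\OCat$, see \cite{E2}. The symplectic form of $\h\oplus\h^*$ gives an operator $\omega$ of degree $2$ on $\Ext^\bullet_H(L,L')$.

\begin{Thm}\label{Thm:affine}
For all $k\geqslant0$, the map $\omega^k:\Ext_H^{n-k}(L,L')\rightarrow\Ext_H^{n+k}(L,L')$ is surjective. If the support of $L$ has codimension $k$ in $\h$, then $\omega^k\operatorname{id}_L$ is a nonzero element of $\Ext_H^{2k}(L,L)$.
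\end{Thm}

\subsection{Ideas of proof}
Both kinds of Ext groups are computed from a Koszul complex $K$ built from $L$ and $L'$. The complex is infinite dimensional, but it is a product of finite dimensional pieces, the eigenspaces of a {\it level} operator $\ell$.

We first equip each simple module with a polarization, by induction on the Euler weight. The definition is modeled on the conjecture of Schmid and Vilonen for real groups, \cite{SV}, see also \cite{DV}. A polarization gives K\"ahler identities in each level. These identities localize an equivariant version of the cohomology of $K$ to a finite dimensional space $\Harm$, which carries a filtration and an indefinite Hermitian form $Q$.

The key result is Theorem \ref{Thm:Gauss}: {\it for every $z>0$, the form $Q(e^{-z\ell}\cdot,\cdot)$ polarizes this filtration}. We prove it by Hodge theory on a Hilbert completion of $K$, in the spirit of Witten's deformation, \cite{Wi}. The factor $e^{-z\ell}$ replaces a Gaussian weight. It costs no error terms, because it can be absorbed into an element of the Lefschetz $\operatorname{SL}_2$.

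The projective space is seen in the limit $z\rightarrow0$. We show that a polarized family of this kind degenerates to an $\mathfrak{sl}_2$-orbit. This is a variant of Schmid's theorem, \cite{Sch}, and of the description of poles of Nahm's equations, \cite{Hi}. In the limit, $\Ext^\bullet_{\PCat}(L,L')$ becomes a sum of cohomologies of products of two projective spaces.

\begin{Rem}
When the Ext groups reduce to intersection cohomology of local systems, statements such as (3) and (4) belong to the theories of Saito and Mochizuki, \cite{Sa,Mo}. At singular parameters a simple module may be supported on a deep stratum, and those theories do not apply to it directly. Functors for holonomic Cherednik modules were constructed in \cite{BET}. For unitary modules, Hodge theory on the complex of Section \ref{SS_Koszul} appears in \cite{HW}. Our model for proving Hodge--Riemann relations without a variety is \cite{EW}, although the method here is different.
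\end{Rem}

\begin{Rem}
We do not settle the general question raised above. Other projective varieties, modules that do not come from $\OCat$, and a relative decomposition theorem are not treated. Our bound on $\lambda$ is not effective.
\end{Rem}

\subsection{Structure of the paper}
Section \ref{S_cat} introduces the complex $K$ and relates it to Ext groups. Section \ref{S_pol} is preparatory: it constructs polarizations and bounds the norms of the generators of $H$. In Section \ref{S_Gauss} we prove the weighted Hodge--Riemann relations. Section \ref{S_orbit} is pure linear algebra and studies the limit $z\rightarrow0$. The two theorems are deduced in Section \ref{S_proof}.

\section{Cherednik algebras and Koszul complexes}\label{S_cat}
Throughout, $[\cdot,\cdot]$ is the supercommutator, and $\dagger$ is the adjoint for a positive definite Hermitian form.

\subsection{Rational Cherednik algebras}\label{SS_Cher}
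Choose a $W$-invariant Hermitian inner product on $\h$, an orthonormal basis $y_1,\ldots,y_n$, and the dual basis $x_1,\ldots,x_n$ of $\h^*$. Let $s\mapsto c_s$ be a conjugation invariant function on the reflections in $W$. We assume that it is {\it real}, which means $c_{s^{-1}}=\overline{c_s}$. The algebra $H$ is the quotient of $T(\h\oplus\h^*)\rtimes W$ by the relations
$$[x_i,x_j]=[y_i,y_j]=0,\qquad[y_i,x_j]=\delta_{ij}+\sum_sc_s\langle y_i,x_j-s(x_j)\rangle s.$$
The PBW theorem, \cite{EG}, says that $\gr H=S(\h\oplus\h^*)\rtimes W$. The element $\zeta=\sum_sc_ss$ acts on $\tau\in\operatorname{Irr}W$ by a real scalar $c_\tau$. The Euler element $\eu=\sum_ix_iy_i+\zeta$ commutes with $W$ and satisfies $[\eu,x_i]=x_i$ and $[\eu,y_i]=-y_i$.

Set $\Delta(\tau)=H\otimes_{S(\h)\rtimes W}\tau$, where $\h$ kills $\tau$. The simple objects of $\OCat$ are the simple quotients $L$ of the modules $\Delta(\tau)$. Such an $L$ is the sum of the finite dimensional $\eu$-eigenspaces $L_a$, $a\in c_\tau+\Z_{\geqslant0}$, and $L_{c_\tau}=\tau$ generates it over $\C[\h]$. It carries a nondegenerate $W$-invariant Hermitian form $\beta$, the contravariant form, which is positive on $\tau$ and satisfies $\beta(x_im,m')=\beta(m,y_im')$. Distinct spaces $L_a$ are orthogonal.

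A {\it graded module} is a $\C$-graded $H$-module, with $\deg x_i=1$, $\deg y_i=-1$ and $\deg W=0$. It has a natural endomorphism $N=\eu-\deg$. Thus $\ACat$ consists of the graded modules with $N=0$.

\subsection{The Koszul complex of a module}\label{SS_Koszul}
For a graded module $M$, put $C(M)=M\otimes\bigwedge\h^*$, with the diagonal action of $W$. Let $\varepsilon_i$ be the exterior multiplication by $x_i$, and set
$$d=\sum_iy_i\otimes\varepsilon_i,\qquad\delta=\sum_ix_i\otimes\varepsilon_i^\dagger.$$
The {\it level} $\ell$ acts on $M_a\otimes\bigwedge^k\h^*$ by $a+k$. It commutes with $d$ and $\delta$, and we write $C(M)_a$ for its eigenspaces. Put $\Omega=\ell-\zeta$. The next identity is well known, compare \cite{DO}.

\begin{Lem}\label{Lem:Omega}
We have $d^2=\delta^2=0$ and $[d,\delta]=\Omega+N$.
\end{Lem}
\begin{proof}
The first claim is clear. Next, $[d,\delta]=\sum x_iy_i+\sum[y_i,x_j]\otimes\varepsilon_i\varepsilon_j^\dagger$. For a reflection $s$, the operator $1-s$ on $\h^*$ has rank one. So the derivation of $\bigwedge\h^*$ extending it equals $1-s$. Therefore
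$$[d,\delta]=\sum x_iy_i+\sum\varepsilon_i\varepsilon_i^\dagger+\sum_sc_s\,s\otimes(1-s)=\Omega+N.\qedhere$$
\end{proof}

\subsection{The complex $K$}\label{SS_K}
Let $L\in\OCat$ be simple and let $M$ be graded. Define
$$K(L,M)=\prod_a\Hom_W(C(L)_a,C(M)_a),$$
and let $K_c(L,M)$ be the corresponding direct sum. The operator $\ell$ acts on the factor with index $a$ by $a$. A map from $L\otimes\bigwedge^i\h^*$ to $M\otimes\bigwedge^k\h^*$ has {\it degree} $i+k$. For an odd operator $B$, write $\mathsf{L}_B\varphi=B\varphi$ and $\mathsf{R}_B\varphi=(-1)^{\deg\varphi}\varphi B$. Every $\mathsf{L}_B$ anticommutes with every $\mathsf{R}_{B'}$, and $[\mathsf{R}_B,\mathsf{R}_{B'}]\varphi=-\varphi[B,B']$. In particular, on the space of all linear maps $C(L)\rightarrow C(M)$ the operators
$$e_i=\mathsf{L}_{\varepsilon_i},\quad f_i=\mathsf{R}_{\varepsilon_i^\dagger},\quad\bar e_i=\mathsf{L}_{\varepsilon_i^\dagger},\quad\bar f_i=-\mathsf{R}_{\varepsilon_i}$$
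satisfy the Clifford relations: $[e_i,\bar e_i]=[f_i,\bar f_i]=1$, and all other brackets vanish. We define operators on $K$ and $K_c$ by
$$D_0=\mathsf{L}_d+\mathsf{R}_\delta,\quad\iota=\mathsf{L}_\delta+\mathsf{R}_d,\quad\omega=\sum e_if_i,\quad\Lambda=\sum\bar f_i\bar e_i.$$
They change the degree by $1,-1,2,-2$ and the level by $0,0,1,-1$, respectively. We have $[\omega,\Lambda]=\deg-n$, so $\omega$ and $\Lambda$ generate an action of $\operatorname{SL}_2$. Lemma \ref{Lem:Omega} gives
\begin{equation}\label{eq:D0}
D_0^2=\iota^2=0,\qquad[D_0,\iota]=N,
\end{equation}
where $N$ acts through $M$.

Let $x_i^r,y_i^r$ denote precomposition with $x_i,y_i$. Then $D_0=\sum(y_ie_i+x_i^rf_i)$ and $\iota=\sum(x_i\bar e_i-y_i^r\bar f_i)$. It follows that $[\omega,\iota]=-\sum(x_if_i+y_i^re_i)$, and that $\omega$ commutes with $D_0$ and with $[\omega,\iota]$. Set
$$D=D_0+[\omega,\iota]=\sum_i(y_i-y_i^r)e_i-\sum_i(x_i-x_i^r)f_i.$$
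Then $D^2=0$, $[D,\iota]=N$ and $[D,\omega]=0$. For any scalar $t$,
\begin{equation}\label{eq:conj}
e^{t\omega}(D_0+\iota)e^{-t\omega}=D_0+\iota+t[\omega,\iota],\qquad e^{\omega}\ell e^{-\omega}=\ell-\omega.
\end{equation}

\subsection{Ext groups}\label{SS_Ext}
Let $u$ be a variable of degree $2$. For $M\in\ACat$ we equip $K(L,M)[u]$ with the differential $D+u\iota$. This differential commutes with
$$\eta_\lambda=\omega+u(\lambda-\ell).$$
From now on $L'$ is another simple object of $\OCat$, and $K=K(L,L')$, $K_c=K_c(L,L')$.

\begin{Prop}\label{Prop:Ext}
We have $\Ext^\bullet_H(L,L')=H^\bullet(K,D)$ and $\Ext^\bullet_{\PCat}(L,L')=H^\bullet((K/K_c)[u])$.
\end{Prop}

This defines the operators $\omega$ and $\eta_\lambda$ of the introduction.

\begin{proof}
{\it Step 1}. Put $V=\h\oplus\h^*$. By the PBW theorem, $L$ has the Koszul resolution $P_\bullet=H\otimes_{\C W}(\bigwedge^\bullet V\otimes L)$ by projective graded modules. Up to signs, the complex of grading preserving homomorphisms $P_\bullet\rightarrow M$ is $(K(L,M),D)$. On homomorphisms $P_\bullet\rightarrow L'$ that shift the grading by $j\neq0$, the bracket $[D,\iota]$ is the nonzero scalar $j$. So these do not contribute to cohomology, and the first claim follows.

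{\it Step 2}. We claim that $K(L,M)[u]$ computes $\Ext_{\ACat}(L,M)$ for $M\in\ACat$. This is the Shamash--Eisenbud construction, \cite{Ei}. By Yoneda's lemma, $\iota$ comes from a map $\sigma:P_\bullet\rightarrow P_{\bullet+1}$ with $\sigma^2=0$ which is a homotopy between $N$ and $0$. By the PBW theorem, $N$ is injective on $P_\bullet$. So $\bar P=P_\bullet/NP_\bullet$ is a complex of projectives in $\ACat$ whose homology is $L$ in degrees $0$ and $1$ and zero elsewhere. The map $\sigma$ identifies the two homology groups. Hence $\bar P\oplus\bar P[2]\oplus\ldots$, with $\sigma$ added to the differential, resolves $L$. Applying $\Hom(\bullet,M)$ gives $K(L,M)[u]$.

{\it Step 3}. Choose a homogeneous system of parameters in $\C[\h]^W$. Let $\check C$ be the \v{C}ech complex of $L'$ for the resulting cover of $\h\setminus\{0\}$. Its terms are sums of modules $L'[f^{-1}]$, with $f$ a homogeneous invariant of positive degree. Since $\operatorname{ad}f$ is locally nilpotent, $H[f^{-1}]$ is an Ore localization.

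Take an injective resolution of $L'[f^{-1}]$ among the $H[f^{-1}]$-modules in $\ACat$. Its terms are injective in $\ACat$, because localization is exact, and they have no $\h^*$-torsion. Such injectives also compute Ext groups in $\PCat$. Moreover, $L'\rightarrow\check C$ is a quasi-isomorphism in $\PCat$. So $K(L,\check C)[u]$ computes $\Ext_{\PCat}(L,L')$.

{\it Step 4}. Let $L^\vee$ be the graded dual of $L$, a right $H$-module. The complex $(K_c(L,M),D)$ is the part of grading zero in the Koszul complex computing $\Tor^H_{2n-\bullet}(L^\vee,M)$. It is acyclic for $M=L'[f^{-1}]$, since $f$ acts on $L^\vee$ locally nilpotently. So we may replace $K(L,\check C)[u]$ with $(K/K_c)(L,\check C)[u]$.

The cohomology modules of the cone of $L'\rightarrow\check C$ are the local cohomology modules of $L'$ at $0$. Their gradings are bounded above, so the exact functor $(K/K_c)(L,\bullet)$ kills them. Hence we may replace $\check C$ with $L'$.
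\end{proof}

\section{Polarizations of simple modules}\label{S_pol}
\subsection{Existence}
\begin{defi}
A {\it polarization} of $L$ is a $\beta$-orthogonal decomposition $L=\bigoplus_{j\in\Z}L^j$, stable under $W$ and $\eu$, such that $(-1)^j\beta$ is positive definite on $L^j$ and $x_iL^j\subset L^j\oplus L^{j-1}$.
\end{defi}

We call $j$ the {\it Hodge degree} and use the positive form $(\cdot,\cdot)=\bigoplus(-1)^j\beta$. Write $x_i=x_i'+x_i''$, with components of Hodge degrees $0$ and $-1$. Then $y_i=y_i'+y_i''$, where $y_i'=x_i'^\dagger$ and $y_i''=-x_i''^\dagger$ have Hodge degrees $0$ and $1$. We extend both forms and the Hodge degree to $C(L)$, placing $\bigwedge\h^*$ in Hodge degree $0$. Then $d=d'+d''$ and $\delta=d'^\dagger-d''^\dagger$. Put $\square'=[d',d'^\dagger]$ and $\square''=[d'',d''^\dagger]$. The homogeneous components of Lemma \ref{Lem:Omega} read
\begin{equation}\label{eq:Kaehler}
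d'^2=d''^2=[d',d'']=0,\quad[d',d''^\dagger]=[d'',d'^\dagger]=0,\quad\square'-\square''=\Omega.
\end{equation}

\begin{Prop}\label{Prop:pol}
Every simple $L\in\OCat$ has a polarization with only finitely many nonzero $L^j$.
\end{Prop}
\begin{proof}
We put the lowest weight space in Hodge degree $0$ and argue by induction. Suppose that $\bigoplus_{b\leqslant a}L_b$ has been decomposed as required. Fix $\tau\in\operatorname{Irr}W$, and let $C^k$ be the $\tau$-isotypic part of $L_{a+1-k}\otimes\bigwedge^k\h^*$. Then $\Omega$ is a real scalar on $C^\bullet$, and $\delta:C^1\rightarrow C^0$ is onto. The spaces $C^k$ with $k\geqslant1$ are already decomposed. The first three identities in (\ref{eq:Kaehler}) hold on $C^1$, and the others hold on $C^2$. We have to decompose $C^0$.

{\it Step 1}. Let $Z\subset C^1$ and $Y\subset C^2$ be the common kernels of $d'$ and $d''$. They are graded by the Hodge degree, and
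$$C^1=Z+d'^\dagger C^2+d''^\dagger C^2,\qquad C^2=Y+d'^\dagger C^3+d''^\dagger C^3.$$
So $C^1=Z+d'^\dagger Y+d''^\dagger Y+d'^\dagger d''^\dagger C^3$. The last summand equals $\delta d''^\dagger C^3$ and is killed by $\delta$. For $w\in Y$, the identity $\delta^2w=0$ allows us to define $b(w)=\delta d'^\dagger w=\delta d''^\dagger w$. Thus $C^0=\delta Z+b(Y)$.

{\it Step 2}. For $v,v'\in C^1$, Lemma \ref{Lem:Omega} gives
$$\beta(\delta v,\delta v')=\Omega\beta(v,v')-\beta(dv,dv').$$
By (\ref{eq:Kaehler}), the spaces $Z$, $d'^\dagger Y$ and $d''^\dagger Y$ are pairwise orthogonal. Also, $dd'^\dagger w=\square'w$ and $dd''^\dagger w=\square''w$ for $w\in Y$. So, for $v,v'\in Z$ and $w,w'\in Y$,
\begin{gather*}
\beta(\delta v,\delta v')=\Omega\beta(v,v'),\qquad\beta(\delta v,b(w))=0,\\
\beta(b(w),b(w'))=-\beta(\square'w,\square''w').
\end{gather*}
The nonnegative operators $\square',\square''$ on $C^2$ differ by a scalar, so their product is nonnegative.

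{\it Step 3}. Define
$$C^{0,j}=\begin{cases}b(Y^{j+1})+\delta Z^j&\text{if }\Omega\geqslant0,\\ b(Y^{j+1})+\delta Z^{j+1}&\text{if }\Omega<0.\end{cases}$$
These subspaces are $W$-stable and span $C^0$. By Step 2, they are pairwise orthogonal, and $(-1)^j\beta\geqslant0$ on $C^{0,j}$. As $\beta$ is nondegenerate on $C^0$, the sum is direct and the forms are definite. By Step 1, $\delta C^{1,j}\subset C^{0,j}+C^{0,j-1}$. This is the condition on the $x_i$, so the induction step is complete.

For large $a$, we have $\Omega>0$ for all $\tau$. Then $C^{0,j}\subset\delta C^{1,j}$, so no new Hodge degrees occur.
\end{proof}

\subsection{Growth of the generators}
\begin{Lem}\label{Lem:growth}
The operator norms of $x_i',x_i'',y_i',y_i''$ on $L_a$ are $O(\sqrt a)$ as $a\rightarrow\infty$.
\end{Lem}
\begin{proof}
On $L_a$, both $\sum x_iy_i$ and $\sum y_ix_i$ equal $a$ plus a fixed element of $\C W$. Taking components of Hodge degree $0$, we get
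$$\sum x_i'x_i'^\dagger-\sum y_i''^\dagger y_i''=a+O(1),\qquad\sum x_i'^\dagger x_i'-\sum y_i''y_i''^\dagger=a+O(1).$$
Let $\alpha_j$ be the largest squared norm of the maps $x_i':L_a^j\rightarrow L_{a+1}^j$. Let $\beta_j$ be the same for $y_i'':L_{a+1}^j\rightarrow L_a^{j+1}$. The first identity on $L_{a+1}^j$ gives $\alpha_j\leqslant n\beta_j+O(a)$. The second identity on $L_a^{j+1}$ gives $\beta_j\leqslant n\alpha_{j+1}+O(a)$. Only finitely many $j$ occur, so we conclude by descending induction on $j$.
\end{proof}

\section{Weighted Hodge--Riemann relations}\label{S_Gauss}
\subsection{Hodge theory in a fixed level}\label{SS_level}
Fix polarizations of $L$ and $L'$ as in Proposition \ref{Prop:pol}. Equip $K_c$ with the Hilbert--Schmidt form $(\cdot,\cdot)$, and let $\widehat K\subset K$ be its Hilbert completion. Then $\mathsf{L}_B^\dagger=\mathsf{L}_{B^\dagger}$, $\mathsf{R}_B^\dagger=-\mathsf{R}_{B^\dagger}$ and $\omega^\dagger=\Lambda$. To a map $L^j\otimes\bigwedge^i\h^*\rightarrow L'^{j'}\otimes\bigwedge^k\h^*$ we assign the {\it type}
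$$(p,q)=(k-j'+j,\ i+j'-j).$$
So $p+q$ is the degree, and $\omega$ has type $(1,1)$. Define the indefinite Hermitian form
$$Q(\varphi,\psi)=((-1)^q\varphi,\psi),$$
and write $*$ for the adjoint with respect to $Q$. Note that $\omega^*=-\Lambda$.

We have $D_0=\partial+\bar\partial$, where $\partial=\mathsf{L}_{d'}-\mathsf{R}_{d''^\dagger}$ has type $(1,0)$ and $\bar\partial=\mathsf{L}_{d''}+\mathsf{R}_{d'^\dagger}$ has type $(0,1)$. Moreover, $\iota=\partial^\dagger-\bar\partial^\dagger=D_0^*$. So (\ref{eq:D0}) splits into
$$\partial^2=\bar\partial^2=[\partial,\bar\partial]=[\partial,\bar\partial^\dagger]=0,\qquad[\partial,\partial^\dagger]=[\bar\partial,\bar\partial^\dagger]=:\square.$$
Set $\Harm=\ker\square$, and let $\pr:K\rightarrow\Harm$ be the orthogonal projection. Since
$$\square\varphi=\square'\varphi+\varphi\square''=\square''\varphi+\varphi\square',$$
we have $\Harm=\Hom_W(\Harm(L),\Harm(L'))$, where $\Harm(L)=\ker\square'\cap\ker\square''\subset C(L)$. By (\ref{eq:Kaehler}), the $\tau$-isotypic part of $\Harm(L)$ lies in level $c_\tau$. So $\Harm$ is finite dimensional. Also $[d,d^\dagger]=\square'+\square''$, so $\Harm(L)$ is the cohomology of $(C(L),d)$. The multiplicity space of $\tau$ in this cohomology is $\Ext_H^\bullet(\Delta(\tau),L)$. Hence
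\begin{equation}\label{eq:E}
\sum_m\dim\Harm^m\,v^m=E(v).
\end{equation}

The Laplacians of $D_0$ and $D_0+\iota$ are $2\square$ and $4\square$. So $\pr$ identifies the cohomology of either differential, on $K$ or on $K_c$, with $\Harm$. By (\ref{eq:conj}), the map $\varphi\mapsto\pr(e^{-\omega}\varphi)$ does the same for $D+\iota$. Setting $u=1$, we get maps
\begin{equation}\label{eq:loc}
H^m(K_c[u])\rightarrow H^m(K[u])\rightarrow\Harm.
\end{equation}
They take $\eta_\lambda$ to $\lambda-\ell$. Let $\Phi_m$ be the image of the second map. It consists of the classes of $(D+\iota)$-cocycles with components in degrees $m,m-2,\ldots$. In particular,
\begin{equation}\label{eq:transv}
\Phi_m\subset\Phi_{m+2},\qquad\ell\Phi_m\subset\Phi_{m+2}.
\end{equation}

\subsection{Main result}
We say that a Hermitian form {\it polarizes} a finite increasing filtration $F$ if it is nondegenerate on every $F_q$ and is definite of sign $(-1)^q$ on $F_q\cap F_{q-1}^\perp$. For $\gamma\in\Z$, let $\Harm(\gamma)$ be the part of $\Harm$ with $p-q=\gamma$.

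\begin{Thm}\label{Thm:Gauss}
The following claims are true.
\begin{enumerate}
\item The map $H^m(K[u])\rightarrow\Phi_m$ is bijective, and $\dim\Phi_m=\sum_{i\geqslant0}\dim\Harm^{m-2i}$.
\item The space $\Phi_m$ is the sum of its intersections with the $\Harm(\gamma)$.
\item For every $z>0$, the form $Q_z(a,b)=Q(e^{-z\ell}a,b)$ polarizes the filtration $F_q=\Phi_{\gamma+2q}\cap\Harm(\gamma)$ of $\Harm(\gamma)$.
\end{enumerate}
\end{Thm}

We prove the theorem after constructing suitable harmonic forms.

\subsection{Deformed harmonic forms}
Write $D_0+\iota=A_0+A_0^*$, where $A_0=\partial-\bar\partial^\dagger$ and $A_0^*=\bar\partial+\partial^\dagger$. The operator $A_0$ raises $p-q$ by $1$, and
$$A_0^2=[A_0,A_0^*]=0,\qquad[A_0,A_0^\dagger]=2\square.$$
For $t=\tanh\theta\in[0,1)$, define
$$G=\exp(-\theta(\omega+\Lambda)),\qquad A=G^{-1}A_0G.$$
The operator $G$ is a polynomial in $\omega+\Lambda$. So it acts on $K_c$ and $K$, is bounded on $\widehat K$, and preserves $p-q$. It preserves $Q$ as well, because $(\omega+\Lambda)^*=-(\omega+\Lambda)$. A computation with $2\times2$ matrices shows that
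\begin{equation}\label{eq:Borel}
G=e^{-t\omega}G',
\end{equation}
where $G'$ lies in the Borel subgroup of $\operatorname{SL}_2$ whose Lie algebra contains $\Lambda$ and $\deg-n$. So $G'^{\pm1}$ do not increase $q$, and they change the degree by $0,-2,-4,\ldots$. Set
$$\Harm_t=\{\varphi\in\widehat K\mid A\varphi=A^\dagger\varphi=0\},$$
where the equations are understood in $K$.

\begin{Prop}\label{Prop:harm}
The following claims are true.
\begin{enumerate}
\item The map $\pr\circ G:\Harm_t\rightarrow\Harm$ is an isomorphism.
\item The space $\Harm_t$ is graded by type and is killed by $A^*$.
\item $\dim\Harm_t^{p,q}=\dim\Harm^{p,q}$.
\item The isomorphism in (1) preserves $Q$.
\end{enumerate}
\end{Prop}
\begin{proof}
{\it Step 1}. Let $\mathcal{B}$ be the closure of $A_0K_c$ in $\widehat K$. Hodge theory in each level shows that $\mathcal{Z}=\widehat K\cap\ker A_0$ equals $\Harm\oplus\mathcal{B}$. The equation $A^\dagger\varphi=0$ means that $\varphi\perp AK_c$. So $\Harm_t$ is the orthogonal complement of $G^{-1}\mathcal{B}$ in $G^{-1}\mathcal{Z}$. This proves (1). As $G$ depends on $t$ continuously in the operator norm, so does the orthogonal projection onto $\Harm_t$.

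{\it Step 2}. The operator $e^{t\omega}A_0e^{-t\omega}=A_0-t[\omega,\bar\partial^\dagger]$ does not increase $q$. The operator $e^{t\omega}A_0^*e^{-t\omega}=A_0^*+t[\omega,\partial^\dagger]$ increases $q$ by at most $1$. By (\ref{eq:Borel}), the same statements hold for $A$ and for $A^*=G^{-1}A_0^*G$. Taking adjoints reverses the shift of $q$. Therefore
$$A=a_0+a_1,\qquad A^*=a_0^\dagger-a_1^\dagger,$$
where $a_i$ lowers $q$ by exactly $i$. Now $[A,A^*]=0$ gives $[a_0,a_1^\dagger]=[a_1,a_0^\dagger]=0$. So, for $\psi\in K_c$,
\begin{equation}\label{eq:Bochner}
\|A\psi\|^2+\|A^\dagger\psi\|^2=\sum_{i=0,1}\left(\|a_i\psi\|^2+\|a_i^\dagger\psi\|^2\right).
\end{equation}

{\it Step 3}. We use the cutoff argument familiar from complete K\"ahler manifolds. Let $\chi_R$ be the function of $\ell$ that equals $1$ up to $R$, equals $0$ from $2R$ on, and is linear in between. The operator $A$ is a finite sum of operators shifting the level by fixed integers. By Lemma \ref{Lem:growth}, their norms in level $a$ are $O(\sqrt a)$. So $[A,\chi_R]$ and $[A^\dagger,\chi_R]$ have norm $O(R^{-1/2})$.

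For $\varphi\in\Harm_t$, apply (\ref{eq:Bochner}) to $\chi_R\varphi$ and let $R\rightarrow\infty$. The left hand side tends to $0$. So $a_i\varphi=a_i^\dagger\varphi=0$ in every level. These four operators are homogeneous for the type, and (2) follows.

{\it Step 4}. By (2), $\dim\Harm_t^{p,q}$ is the trace of the product of the projections onto $\Harm_t$ and onto $\widehat K^{p,q}$. It is continuous in $t$ by Step 1, hence constant. Since $\Harm_0=\Harm$, we get (3).

For (4), write $G\varphi=h+b$ with $h\in\Harm$ and $b\in\mathcal{B}$. Both $G\varphi$ and $h$ are killed by $A_0^*$, and hence so is $b$. So $h$ and $b$ are $Q$-orthogonal to $\mathcal{B}$. Thus $Q(\varphi,\varphi)=Q(G\varphi,G\varphi)=Q(h,h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Gauss}]
Filter $K[u]$ by powers of $u$. Then filter $(K,D)$ by the level. The latter filtration is complete and has associated graded differential $D_0$. We get
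\begin{equation}\label{eq:upper}
\dim\Phi_m\leqslant\dim H^m(K[u])\leqslant\sum_{i\geqslant0}\dim\Harm^{m-2i}.
\end{equation}

Fix $z>0$ and put $t=e^{-z/2}$. Consider the isomorphism
$$\Theta:\Harm_t\rightarrow\Harm,\qquad\Theta\varphi=t^{-\ell}\pr(G\varphi).$$
It preserves $p-q$, and $Q_z(\Theta\varphi,\Theta\psi)=Q(\varphi,\psi)$. Let $\varphi\in\Harm_t$ have degree $m$. The element $t^{-\ell}G\varphi\in K$ is killed by $D_0+\iota$. So
$$e^{\omega}t^{-\ell}G\varphi=t^{-\ell}e^{t\omega}G\varphi=t^{-\ell}G'\varphi$$
is a $(D+\iota)$-cocycle with components in degrees $m,m-2,\ldots$. Hence $\Theta\varphi\in\Phi_m$.

Now Proposition \ref{Prop:harm}(3) forces equalities in (\ref{eq:upper}) and shows that $\Phi_m=\Theta(\bigoplus_{i\geqslant0}\Harm_t^{m-2i})$. This gives (1) and (2). The spaces $\Harm_t^{p,q}$ are pairwise $Q$-orthogonal, and $Q$ is definite of sign $(-1)^q$ on $\Harm_t^{p,q}$. This gives (3).
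\end{proof}

\subsection{Compact supports}
In the next lemma, $\perp$ is taken with respect to $Q$, inside the part of $\Harm$ whose degree has the parity of $m$.

\begin{Lem}\label{Lem:compact}
The composition (\ref{eq:loc}) is injective, with image $\Phi_{2n-2-m}^\perp$. Consequently, $\Phi_{2n-2-m}^\perp\subset\Phi_m$ and
$$\Ext^m_{\PCat}(L,L')=\Phi_m/\Phi_{2n-2-m}^\perp.$$
\end{Lem}
\begin{proof}
The pairing $Q(e^{-\omega}\varphi,e^{-\omega}\psi)=Q(\varphi,e^{\Lambda}e^{-\omega}\psi)$ identifies $K$ with the antilinear dual of $K_c$. The differential $D+\iota$ is self-adjoint for it, and the induced pairing on cohomology is $Q$ on $\Harm$.

We have $e^\Lambda e^{-\omega}=e^\omega w$, where $w=e^{-\omega}e^\Lambda e^{-\omega}$ exchanges the degrees $j$ and $2n-j$. So the annihilator of $K_c^{\leqslant m}$ is $K^{\leqslant2n-1-m}$. Now pair degree $m$ of $K_c[u^{\pm1}]$ with degree $2n-2-m$ of $K[u^{\pm1}]$ by setting $u=1$. Then the inclusion $K[u]\rightarrow K[u^{\pm1}]$ is dual to the projection $K_c[u^{\pm1}]\rightarrow K_c[u^{\pm1}]/K_c[u]$.

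By Theorem \ref{Thm:Gauss}(1), the inclusion is injective on cohomology, with image $\Phi_\bullet$. So the projection is surjective on cohomology, with kernel $\Phi_{2n-2-m}^\perp$ in degree $m$. This proves the first claim. The second follows from Proposition \ref{Prop:Ext} and the long exact sequence for $K_c[u]\subset K[u]$.
\end{proof}

\section{Degeneration of polarized orbits}\label{S_orbit}
\subsection{Setting}
\begin{defi}
A {\it polarized orbit} $(U,F,Q,T)$ consists of a finite dimensional space $U$, a finite increasing filtration $F$, a nondegenerate Hermitian form $Q$, and a $Q$-self-adjoint operator $T$. We require that $TF_q\subset F_{q+1}$ and that $Q_z=Q(e^{-zT}\cdot,\cdot)$ polarize $F$ for all $z>0$.

The orbit is a {\it string of type $(q_0,k)$} if $U$ has a basis $a,Ta,\ldots,T^ka$ such that $T^{k+1}a=0$, the space $F_q$ is spanned by the $T^ia$ with $i\leqslant q-q_0$, and $Q_z(a,a)=(-1)^{q_0}z^k$.
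\end{defi}

\begin{Prop}\label{Prop:orbit}
For a polarized orbit, there are automorphisms $S_z$ of $(U,F)$, $z>0$, such that the limits
$$\bar Q=\lim_{z\rightarrow0}Q(S_z\cdot,S_z\cdot),\qquad\bar T=\lim_{z\rightarrow0}zS_z^{-1}TS_z$$
exist and $(U,F,\bar Q,\bar T)$ is an orthogonal direct sum of strings.
\end{Prop}

\subsection{Proof of Proposition \ref{Prop:orbit}}
\begin{proof}
{\it Step 1}. We derive differential equations. For $\alpha\in\gr^F_qU$, let $\alpha_z\in F_q$ be the lift that is $Q_z$-orthogonal to $F_{q-1}$. This identifies $\gr^FU$ with $U$ for each $z$. Both spaces get the positive form $M_z=\bigoplus(-1)^qQ_z$, with norm $\|\cdot\|_z$. Since $T$ is $Q_z$-self-adjoint, under this identification
$$T=X+T_0-X^\dagger.$$
Here $X=\gr T$ has degree $1$ and does not depend on $z$, while $T_0=T_0^\dagger$ has degree $0$.

Differentiating $Q_z(\alpha_z,F_{q-1})=0$ gives $\frac{d}{dz}\alpha_z=-(X^\dagger\alpha)_z$. Next differentiate $Q_z(\alpha_z,\alpha'_z)$, and then the identity $T\alpha_z=((X+T_0-X^\dagger)\alpha)_z$. We obtain
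\begin{equation}\label{eq:Nahm}
\frac{d}{dz}M_z(\alpha,\alpha')=-M_z(T_0\alpha,\alpha'),\qquad\frac{d}{dz}T_0=[X^\dagger,X].
\end{equation}

{\it Step 2}. Let $\rho_q(z)$ be the determinant of $Q_z|_{F_q}$ in a fixed basis. Taking traces on $\gr^F_{\leqslant q}U$ in (\ref{eq:Nahm}), we see that $-(\log|\rho_q|)''$ is the squared Hilbert--Schmidt norm of $X$ on $\gr^F_qU$. The function $\rho_q$ is analytic at $0$ and is not identically zero. So $\|X\|_z=O(1/z)$ as $z\rightarrow0$. The number $\tr T^2=\|T_0\|_z^2-2\|X\|_z^2$ does not depend on $z$, so $\|T_0\|_z=O(1/z)$ too.

Write a fixed vector $v\in U$ as $\alpha(z)_z$, with $\alpha(z)\in\gr^FU$. Then $\frac{d}{dz}\alpha(z)=X^\dagger\alpha(z)$. Hence $|\frac{d}{dz}\log\|v\|_z|\leqslant C/z$ for small $z$, uniformly in $v\neq0$. In particular,
\begin{equation}\label{eq:double}
\|v\|_z\leqslant2^C\|v\|_{2z}.
\end{equation}

{\it Step 3}. Consider convergent Laurent series $v(z)$ in $z^{1/2}$ with values in $U$. Let $\mathcal{L}$ be the set of those for which $\|v(z)\|_z$ is bounded as $z\rightarrow0$. Applying the Gram--Schmidt process for $Q_z$ to a basis adapted to $F$, we get an orthonormal frame consisting of such series. This frame is a basis of $\mathcal{L}$ over the ring of convergent power series in $z^{1/2}$.

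By (\ref{eq:double}), the lattice $\mathcal{L}$ is stable under $v(z)\mapsto v(2z)$. Distinct powers of $z$ have distinct eigenvalues for this substitution, so $\mathcal{L}$ is generated by monomials. Choose a grading $U=\bigoplus_{k\in\Z}U_k$ that is compatible with $F$ and splits the filtration by the subspaces $\{v\in U\mid z^{-k/2}v\in\mathcal{L}\}$. Let $\nu$ be the grading operator and put $S_z=z^{-\nu/2}$. Then $S_z$ takes a basis of $U$ to a basis of $\mathcal{L}$. So its matrix in the orthonormal frame has an invertible limit that respects $F$. It follows that $Q_z(S_z\cdot,S_z\cdot)$ converges to a form that polarizes $F$.

{\it Step 4}. Comparing determinants gives $\det S_z=1$. Expanding $Q_z$ in powers of $z$ gives $Q(T^iU_k,U_{k'})=0$ for $2i<k+k'$. The case $i=0$ shows that $\bar Q$ exists, and it is nondegenerate because $\det S_z=1$. The case $i=1$ then shows that $\bar T$ exists.

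The form $\bar Q$ is $S_z$-invariant, and $[\nu,\bar T]=-2\bar T$. The limit found in Step 3 is $\bar Q_1=\bar Q(e^{-\bar T}\cdot,\cdot)$, and $\bar Q_z(S_z\cdot,S_z\cdot)=\bar Q_1$ for all $z$. So $(U,F,\bar Q,\bar T)$ is a polarized orbit. In the remaining steps, $X$, $T_0$ and $M_z$ refer to this orbit.

{\it Step 5}. On $\gr^FU$ we have $M_z=M_1(z^{\nu/2}\cdot,z^{\nu/2}\cdot)$ and $[\nu,X]=-2X$. Write $\nu=\nu_++\nu_-$, with $\nu_+$ self-adjoint and $\nu_-$ skew-adjoint for $M_1$, and put $R=[\nu_+,\nu_-]$. By (\ref{eq:Nahm}), $T_0=-z^{-1}z^{-\nu/2}\nu_+z^{\nu/2}$, and at $z=1$ we get $[X^\dagger,X]=\nu_+-R/2$. Since $\tr(R\nu_+)=0$, this gives $([R,X],X)=\|R\|^2/2$. Therefore
$$0=\operatorname{Re}\big([\nu,X]+2X,[\nu_-,X]\big)=\tfrac14\|R\|^2+\|[\nu_-,X]\|^2.$$
So $\nu$ is normal. Its eigenvalues are real, hence $\nu_-=0$. Thus $(X^\dagger,\nu,X)$ is an $\mathfrak{sl}_2$-triple, and $\bar T=X-\nu-X^\dagger$ under the identification at $z=1$.

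{\it Step 6}. Decompose $\gr^FU$ into pairwise orthogonal graded irreducible $\mathfrak{sl}_2$-modules. The corresponding subspaces of $U$ split $F$ and are $\bar T$-stable. They are orthogonal for $\bar Q_1$, hence for $\bar Q$ and all $\bar Q_z$.

Take one of these modules. It has a basis $\alpha,X\alpha,\ldots,X^k\alpha$, where $\alpha\in\gr^F_{q_0}U$ is a unit vector with $\nu\alpha=k\alpha$. Put $a=\alpha_1$. Then $\bar T^ia$ is a lift of $X^i\alpha$ to $F_{q_0+i}$, and $\bar T^{k+1}a=0$ because $\bar T$ is nilpotent. The space $F_{q_0-1}$ lies in the other summands, so $a=\alpha_z$ for all $z$. Therefore $\bar Q_z(a,a)=(-1)^{q_0}M_z(\alpha,\alpha)=(-1)^{q_0}z^k$, and the summand is a string.
\end{proof}

\section{Proofs of Theorems \ref{Thm:main} and \ref{Thm:affine}}\label{S_proof}
Fix $\gamma$. By Theorem \ref{Thm:Gauss} and (\ref{eq:transv}), the quadruple $(\Harm(\gamma),F,Q,\ell)$ is a polarized orbit. Let $S_z,\bar Q,\bar T$ be as in Proposition \ref{Prop:orbit}. The spaces $\Harm(\gamma)$ are pairwise $Q$-orthogonal, and from now on $\perp$ is taken inside $\Harm(\gamma)$. Lemma \ref{Lem:compact} gives
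\begin{equation}\label{eq:incl}
F_{n-1-\gamma-q}^\perp\subset F_q\quad\text{for all }q.
\end{equation}
These inclusions persist for $\bar Q$. Apply them to a string of type $(q_0,k)$, with $q=n-\gamma-q_0$. The left hand side is then the whole string, so
\begin{equation}\label{eq:r}
r:=n-\gamma-2q_0-k\geqslant0.
\end{equation}

\subsection{The projective space}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
{\it Step 1}. For $p=\gamma+q$, set $\mathsf{H}^{p,q}=F_q/F_{n-1-p}^\perp$. By Lemma \ref{Lem:compact} and Theorem \ref{Thm:Gauss}(2), these spaces decompose $\Ext_{\PCat}^\bullet(L,L')$. The operator $\eta_\lambda$ is induced by $\lambda-\ell:F_q\rightarrow F_{q+1}$. The form $Q$ induces the pairings in (2).

By (\ref{eq:E}) and Theorem \ref{Thm:Gauss}(1), the generating functions of $\dim\Phi_m$ and $\dim\Phi^\perp_{2n-2-m}$ are $E(v)/(1-v^2)$ and $v^{2n}E(v^{-1})/(1-v^2)$. This proves (1).

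{\it Step 2}. Let us form the same quotients for $\bar Q$. For a string of type $(q_0,k)$, the quotient $F_q/F_{n-1-p}^\perp$ has a basis consisting of the vectors $(-\bar T)^ia$ with
$$0\leqslant i\leqslant k,\qquad0\leqslant q-q_0-i<r.$$
Send such a vector to $\xi_1^i\xi_2^{q-q_0-i}$ in
$$\C[\xi_1,\xi_2]/(\xi_1^{k+1},\xi_2^r)=H^\bullet(\PP^k\times\PP^{r-1}),$$
which is zero if $r=0$. Then $1-\bar T$ becomes multiplication by the ample class $\xi_1+\xi_2$. The form $\bar Q$ becomes $(-1)^{q_0}k!$ times the Hermitian Poincar\'e pairing.

Let $\kappa=n-1-p-q\geqslant0$. By the classical hard Lefschetz theorem, the form $\bar B=\bar Q((1-\bar T)^\kappa\cdot,\cdot)$ is nondegenerate on the quotient. By the classical Hodge--Riemann relations, it is definite of sign $(-1)^{q_0}(-1)^{q-q_0}=(-1)^q$ on the primitive part.

{\it Step 3}. Consider the Hermitian form $B_\lambda=Q((\lambda-\ell)^\kappa\cdot,\cdot)$ on $F_q$. It descends to $\mathsf{H}^{p,q}$, so its rank is at most $\dim\mathsf{H}^{p,q}$. For $z=1/\lambda$, we have
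$$z^\kappa B_\lambda(S_z\cdot,S_z\cdot)\rightarrow\bar B\quad\text{as }\lambda\rightarrow\infty.$$
The quotients for $Q$ and $\bar Q$ have the same dimension. So, by Step 2, $\bar B$ has rank $\dim\mathsf{H}^{p,q}$ on $F_q$. Therefore, for $\lambda\gg0$, the form $B_\lambda$ is nondegenerate on $\mathsf{H}^{p,q}$ and has the same signature as $\bar B$. Only finitely many pairs $(p,q)$ occur. Together with (2), this proves (3).

By (3), $\mathsf{H}^{p,q}$ is the $B_\lambda$-orthogonal sum of its primitive part and $\eta_\lambda\mathsf{H}^{p-1,q-1}$. The second summand is isometric to $\mathsf{H}^{p-1,q-1}$ with its own form $B_\lambda$. So the primitive part has the same dimension and signature as in Step 2. This proves (4).
\end{proof}

\subsection{The category $\OCat$}
\begin{proof}[Proof of Theorem \ref{Thm:affine}]
By Theorem \ref{Thm:Gauss}(1), $H^\bullet(K[u])$ has no $u$-torsion. So Proposition \ref{Prop:Ext} gives $\Ext^m_H(L,L')=\Phi_m/\Phi_{m-2}$, and $\omega$ acts there as $-\gr\ell$.

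Let $m=\gamma+2q\leqslant n$. We have to show that $(\gr\ell)^{n-m}$ maps $\gr^F_q$ onto $\gr^F_{n-\gamma-q}$. Surjectivity is an open condition, so it is enough to check this for $\bar T$ on a string of type $(q_0,k)$. If the target is nonzero, then $n-\gamma-q\leqslant q_0+k$, and (\ref{eq:r}) gives $q\geqslant q_0$. So the source is nonzero as well, and the map is bijective.

Now let $L=L'$ and $\gamma=0$. Then $F_{-1}=0$, and $F_0$ is spanned by the class $a$ of $\operatorname{id}_L$. The element $e^{-\omega}\operatorname{id}_L$ acts on $L\otimes\bigwedge^i\h^*$ by $(-1)^i$. Hence
$$Q_z(a,a)=\sum_i(-1)^i\tr\big(e^{-z\ell},\Harm(L)^i\big)=(1-e^{-z})^n\sum_b\dim L_b\,e^{-zb},$$
where $i$ is the exterior degree. This function vanishes at $z=0$ to order exactly $k=\operatorname{codim}\operatorname{Supp}L$. So $k$ is the least integer with $Q(\ell^ka,a)\neq0$.

Since $S_z$ only rescales $a$, the number $\bar Q(\bar T^ia,a)$ can be nonzero only for $i=k$. So $a$ generates a string of type $(0,k)$. Thus $(\gr\bar T)^ka\neq0$, and therefore $(\gr\ell)^ka\neq0$.
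\end{proof}

\end{document}
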